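# Shock fronts meeting a curved wall: existence, uniqueness and the singularity at the foot for the unsteady Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and uniqueness for a shock front that meets a rigid wall, for the full time-dependent compressible Euler equations in every dimension $d\ge2$. The wall is any smooth hypersurface. The shock is any uniformly stable shock, so for an ideal gas its strength is arbitrary. The flow behind the shock is log-Lipschitz. We compute its logarithmic singularity at the foot of the shock and show that it is in general not Lipschitz. As an application we solve, for a short time, the problem of a plane shock entering a curved duct.

## 1. Introduction

### Previous results

Majda [Ma] proved local existence of uniformly stable shock fronts away from walls; see also [Me, BS]. When the front meets a wall, the flow region has an edge and this theory does not apply. The best results I know for the time-dependent problem are these.

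* Yuan [Yu] treated the two-dimensional Euler equations in a **straight** duct, under symmetry assumptions that allow a smooth reflection (compare [GS]).
* Fang, Xiang and Xiao [FXX] ($d=2$) and Fang, Huang, Xiang and Xiao [FHXX] ($d=3$) treated **potential flow** near a plane steady shock on a nearly flat wall. See [FXX2] for a fixed corner.
* Stability results for Euler shocks in nozzles of varying section concern **symmetric or quasi-one-dimensional** flows [RXX, DZ, OS].

Steady and self-similar shocks have a separate theory, for example [Ch, CF]. For steady plane flow, formal analysis by Zierep, Oswatitsch and Gadd [Z, OZ, Ga] predicts a logarithmic singularity at the foot of a shock on a curved wall; see [KM] for computations. This puts the problem below the Lipschitz regularity that Majda's theory needs. I know of no earlier existence theorem for a single unsteady Euler shock on a general curved wall, even for $d=2$ and small perturbations.

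### Setting

The gas has a smooth equation of state $\rho=\rho(p,S)$ and sound speed $c>0$. Near a wall point use coordinates $(x^1,z,y)$, where $z\in\mathbb R^{d-2}$ and $y\ge 0$ is the distance to the wall. The Euclidean metric is $dy^2+G_{ij}dx^idx^j$, with $i,j$ ranging over $(x^1,z)$.

Let $U=(p,v,u_i,S)$, where $v$ is the $y$-component of the velocity and $u_i=G_{ij}u^j$. The front is $x^1=\psi(t,z,y)$, and the shocked gas occupies $x:=x^1-\psi>0$. We use the variables $X=(t,x,z,y)$, and $\nabla$ is the gradient in all of them. Put
$$\partial'=(\partial_t,\partial_z),\qquad \tilde\partial_1=\partial_x,\qquad \tilde\partial_\bullet=\partial_\bullet-\psi_\bullet\partial_x\ \ (\bullet=t,z,y),\qquad D=\tilde\partial_t+u^i\tilde\partial_i+v\tilde\partial_y .$$
With $g=\sqrt{\det G}$, the Euler equations are
$$\begin{aligned}
(\rho c^2)^{-1}Dp+G^{ij}\tilde\partial_iu_j+\tilde\partial_yv&=-g^{-1}\big(u_j\tilde\partial_i(gG^{ij})+v\,\tilde\partial_yg\big),\\
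Dv+\rho^{-1}\tilde\partial_yp&=\tfrac12(\tilde\partial_yG_{jl})u^ju^l,\\
Du_i+\rho^{-1}\tilde\partial_ip&=\tfrac12(\tilde\partial_iG_{jl})u^ju^l,\qquad DS=0 .
\end{aligned}\tag{1}$$

The flow $U^-$ ahead of the shock is not influenced by the shock. As usual we take it to be a given $C^\infty$ solution near the origin, with $v^-=0$ on the wall.

A *shock solution* is a pair $(U,\psi)$ that satisfies (1) in $x,y>0$, the slip condition $v=0$ on $y=0$, and the Rankine–Hugoniot conditions with $U^-$ on $x=0$. The velocity jump is normal to the front, so these conditions force $\psi_y=0$ on $y=0$.

We normalize $G=I$, $\psi=0$, $\psi_z=0$ at the origin. Let $q^\pm$ be the normal velocities relative to the front, with $+$ denoting the shocked side. We assume:

**(S)** At the origin $0<q^+<c^+$ and $q^->\max(c^-,q^+)$, and the tangent plane shock is uniformly stable in Majda's sense.

For an ideal polytropic gas every compressive shock satisfies (S) ([Ma]; [BS, Ch. 15]).

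Let $\lambda(s)=\log(e+1/|s|)$. A bounded function is *log-Lipschitz* (LL) if it has modulus of continuity $Cs\lambda(s)$. We write $(U,\psi)\in\mathcal L^m$ if $Z^\alpha(U,\nabla\psi)$ is LL for every product $Z^\alpha$ of at most $m$ of the fields $\partial_t,\partial_z,x\partial_x,y\partial_y$.

We write $(U,\psi)\in\mathcal U$ if $U$ and $\nabla\psi$ are LL and
$$|\partial_xU|+|\partial'U|\lesssim\lambda(x),\qquad |\partial_yU|\lesssim\lambda(x)+\lambda(y).\tag{2}$$
The class $\mathcal U$ does not depend on the chart and contains the piecewise Lipschitz solutions with $\nabla\psi$ Lipschitz. It also contains $\mathcal L^1$, because boundedness of $U$ forces $x\partial_xU$ to vanish on $x=0$ and $y\partial_yU$ to vanish on $y=0$.

### Results

As is customary, we state local existence as a continuation theorem. Section 5 gives the version for smooth compatible Cauchy data.

**Theorem 1.** *For every $m\ge2$ there is $k=k(m,d)$ with the following property. A shock solution of class $\mathcal L^k$ satisfying (S), given near the origin for $t\le0$, extends to a shock solution of class $\mathcal L^m$ in a full neighbourhood of the origin. Any two extensions in $\mathcal U$ agree near the origin.*

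To describe the singularity, let $\mathrm{II}=\frac12\tilde\partial_yG$ be the second fundamental form of the wall. Let $\mathbf e$ be the unit normal to the front at the origin. Write the pressure behind the shock as $\mathcal P(p^-,S^-,q^-)$, using the jump conditions. At the origin define $\mu=\sqrt{1-(q^+/c^+)^2}$ and
$$\mathfrak m=\rho^+\mathrm{II}(u^+,u^+)-\mathcal P_p\,\rho^-\mathrm{II}(u^-,u^-)-\mathcal P_S\,\tilde\partial_yS^--\mathcal P_q\big(\tilde\partial_y(u^-)^1+q^-\mathrm{II}(\mathbf e,\mathbf e)\big).\tag{3}$$

**Theorem 2.** *Every shock solution of class $\mathcal L^1$ satisfying (S) obeys, at $t=z=0$ and as $r=\sqrt{x^2+y^2}\to0$,*
$$p=p(0)+\frac{2\mathfrak m}{\pi\mu}\,x\log r+O(r),\qquad \psi_y=\frac{2\mathfrak m\mu}{\pi\rho^+q^+(q^--q^+)}\,y\log y+O(y).$$

Any point of the edge can serve as the origin. So the flow fails to be Lipschitz wherever $\mathfrak m\neq0$.

**Corollary 3.** *Let $\mathcal D\subset\mathbb R^d$ be a smooth duct of uniformly bounded cross-section, with $\overline{\mathcal D}\cap\{x_1\le0\}=(-\infty,0]\times\overline\Sigma$. Let a plane shock of any Mach number $\mathsf M>1$ run along it into a uniform ideal gas at rest with adiabatic exponent $\Gamma$, reaching $x_1=0$ at $t=0$.*

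*For each $m$, the flow continues for some time $T>0$ as an entropy solution with one shock front, of class $\mathcal L^m$ along the edge. If $(2-\Gamma)\mathsf M^4-4\mathsf M^2+1\ne0$ and $T$ is small, the pressure behind the shock fails to be Lipschitz at every foot point where $\mathrm{II}(\mathbf e,\mathbf e)\ne0$.*

Thus for the Euler equations on a curved wall there is no general existence theorem in piecewise smooth classes, even for $C^\infty$ compatible data.

The results are local in time. The loss of conormal derivatives from $k$ to $m$ is large, and I have not tried to optimize it.

### Method

The starting point is the idea of [FXX, FHXX]. One chooses coordinates in which the mixed coefficients vanish on the wall, reflects to obtain a half-space problem with rough coefficients, and recovers higher regularity separately. We also follow [FHXX] in freezing the boundary operator during the iteration. No estimate from those papers is used.

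The new difficulty is that the solution, and hence the coefficients, cannot be Lipschitz. At step $n$ of the iteration we smooth the reflected problem at scale $2^{-n}$. An elliptic–transport argument shows that the Lipschitz norm is then at most $\delta n$. The hyperbolic estimates therefore lose only $2^{C\delta n}$, while successive problems differ by $2^{-n/2}$.

Trading a logarithm for a small power goes back to [Yd, CL, CM]. The conormal estimates follow the approach of [Gu], and the final interpolation is in the manner of [BoS].

## 2. Reflection and localization

### The reflected system

Split $U=(E,V)$ with $E=(p,v)$ and $V=(u_i,S)$.

The shock is noncharacteristic, so the jump conditions give $U|_{x=0}$ as a smooth function of $(U^-,G,\nabla\psi)$. At the origin $\partial v/\partial\psi_y=q^--q^+\neq0$. Hence they are equivalent to
$$(p,V,\psi_y)=H(U^-,G,\partial'\psi,v),$$
where $H$ is smooth and equivariant under $(v^-,v,\psi_y)\mapsto-(v^-,v,\psi_y)$.

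Extend $v$ and $v^-$ oddly in $y$. Extend $\psi$, $G$ and the other components evenly. Then rescale: write the old $U(\varepsilon X)$ as $U(0)+U(X)$, and the old $\psi(\varepsilon X)$ as $\varepsilon(\psi_t(0)t+\psi(X))$. With $\mathbf u=(U,\psi,\nabla\psi)$ and $s=\operatorname{sgn}y$, the problem becomes
$$\mathcal E(a)U=\varepsilon F(a,s)\ \text{ in }x>0,\qquad B(U,\psi):=(p,V,\psi_y)-H_0(\partial'\psi,v)=N(a)\ \text{ on }x=0.\tag{4}$$
Here $a=(\mathbf u,\varepsilon X,\varepsilon|y|)$, $\mathcal E$ is the left side of (1), and $H_0$ is a constant linear map. All coefficients are smooth in $a$, uniformly in $\varepsilon$. The system is invariant under the reflection. Inspection of (1) and $H$ gives the following structure.

**(E1)** The coefficient of $\partial_y$ in $\mathcal E(a)$ depends only on the $U$-entries of $a$. The coefficient of $\partial_x$ is invertible. Dividing by it gives
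$$L=\partial_x+K(a)\mathcal Y,\qquad \mathcal YU=(\partial_yE,\ \mathfrak v\,\partial_yU,\ \partial'U),$$
where $\mathfrak v$ is the $v$-entry of $a$.

**(E2)** The $E$-rows of $LU$ are $\partial_xE+A(a)\partial_yE$ plus multiples of $\mathfrak v\partial_yU$ and $\partial'U$, and
$$A_0:=A(0)=\begin{pmatrix}0&-\rho^+q^+/\mu^2\\ 1/(\rho^+q^+)&0\end{pmatrix}.$$

**(E3)** $F$ is affine in $s$, and its $V$-rows do not contain $s$. After division by the positive coefficient of $\partial_x$ in $D$, the $V$-rows of $\mathcal EU$ are
$$\mathfrak DV+b(a)\partial_xp+b'(a)\cdot\partial'p,\qquad \mathfrak D=\partial_x+c'(a)\cdot\partial'+c_0(a)\mathfrak v\partial_y,\qquad \mathfrak Dt\gtrsim1 .$$

**(E4)** $N$ depends only on $(\varepsilon X,\varepsilon|y|,\varepsilon\psi,\partial'\psi,v)$. It vanishes at $0$ and has no linear term in $(\partial'\psi,v)$. The $p$- and $V$-rows of $H_0$ and $N$ are even under $(y,v)\mapsto(-y,-v)$.

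### Localization

Extend the given past solution to $t>0$ by a finite-order reflection in $t$. Call the result $\mathbf u^*=(U^*,\psi^*,\nabla\psi^*)$ and put $\eta=\varepsilon^{1/2}$.

On any fixed ball, $Z^\alpha\mathbf u^*$ has LL norm $O(\varepsilon\log\frac1\varepsilon)=O(\eta)$ for $|\alpha|\le k$. Indeed, the LL seminorms scale in this way, and each of these functions either vanishes at the origin or carries a factor $\varepsilon$.

It follows, for $|\alpha|<k$, that $Z^\alpha\partial_xU^*=O(\eta x^{-1/4})$ and $Z^\alpha(v^*\partial_yU^*)=O(\eta)$. Solving the $E$-rows for $\partial_yE$ gives
$$|Z^\alpha\partial_yv^*|\lesssim\eta x^{-1/4},\qquad|\alpha|<k.\tag{5}$$
This holds for $t\le0$, and therefore also for the extension.

Choose smooth cutoffs $\chi,\theta$, even in $y$. We require $\chi=1$ near $0$, $\theta=1$ on $\operatorname{supp}\chi$, and $\operatorname{supp}\theta\subset\{|X|<2\}$. Put $\chi_0=\chi|_{x=0}$ and
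$$\mathbf u^\chi=\big(\chi U^*,\chi_0\psi^*,\nabla(\chi_0\psi^*)\big),\qquad h=\theta\cdot\big(\mathbf u^*-\mathbf u^\chi,\ \varepsilon X,\ \varepsilon|y|,\ U^*\nabla\chi,\ \psi^*\nabla\chi_0\big).$$
From now on $a=\theta\mathbf u+h$, where $\mathbf u$ is padded with zeros. We solve, with $\mathbf u=0$ for $t\le-3$,
$$\begin{aligned}\mathcal E(a)U&=F^\sharp:=\varepsilon\chi F(a,s)+[\mathcal E(a),\chi]U^*,\\ B(U,\psi)&=N^\sharp:=\chi N(a)+[B,\chi_0](0,\psi^*).\end{aligned}\tag{6}$$
The two commutators are linear in the last two entries of $a$. We therefore regard $F^\sharp,N^\sharp$ as functions of $(X,a,s)$.

Two facts are immediate. Near the origin (6) coincides with (4). For $t\le0$, $\mathbf u^\chi$ solves (6).

## 3. The linear estimate and uniqueness

Let $\|\cdot\|_0$ and $|\cdot|_0$ denote the $L^2$ norms of $e^{-\gamma(t+3)}f$ on $\{x>0\}$ and on $\{x=0\}$.

We regard the coefficients of $\mathcal E$ as functions of $\pi=(\text{state},G,J)$, where $J$ is a matrix and $\tilde\partial=J\nabla$. Let $\bar\pi$ be the value at the origin. For $\pi$ near $\bar\pi$ the system is symmetrizable and noncharacteristic. It has constant multiplicities, so it has the block structure [Me2].

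Up to an invertible matrix, $B$ is the linearized Rankine–Hugoniot operator. Since the upstream side has no incoming modes, (S) is the uniform Lopatinskii condition for $(\mathcal E(\bar\pi),B)$. This condition is open. We can therefore use the following result.

**Theorem A** (Majda, Métivier; see [Me, §§2–3] and [BS, Ch. 12]). *There are $\delta_0,\gamma_0,C$ such that, if $|\pi-\bar\pi|\le\delta_0$ and $\gamma\ge\gamma_0(1+\|\nabla\pi\|_\infty)$, then*
$$\gamma^{1/2}\|U\|_0+|U|_0+\gamma|\psi|_0+|\nabla\psi|_0\le C\big(\gamma^{-1/2}\|\mathcal E(\pi)U\|_0+|B(U,\psi)|_0\big)\tag{7}$$
*whenever $e^{-\gamma t}(U,\psi)\in H^1\times H^1$.*

*Suppose also that $\pi-\bar\pi$ and the right-hand sides are smooth and compactly supported, and that the right-hand sides vanish for $t\le-3$. Then the linear problem has a unique solution with $e^{-\gamma t}(U,\psi)\in H^\infty$, and it vanishes for $t\le-3$.*

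The linear dependence of $\gamma$ on $\|\nabla\pi\|_\infty$ follows from the case $\|\nabla\pi\|_\infty\le1$ by dilation. No larger $\gamma$ is needed for $H^\infty$: the solution is $H^\infty$ on bounded time intervals, and for large $t$ the coefficients are constant.

**Lemma 4.** *Let $\pi-\bar\pi$ be LL, compactly supported and bounded by $\delta_0$. Let $\mathbf u=(U,\psi,\nabla\psi)$ be bounded and continuous on $\{t\le T\}$, and zero for $t\le T_0$. Assume that $U$, $U|_{x=0}$, $\psi$, $\nabla\psi$ are in $L^2$, and that $\nabla U$ is in $L^2$ on bounded sets. Suppose that, for a bounded set $\mathcal K$ and a sufficiently small $\delta_1$,*
$$|\mathcal E(\pi)U|\le C\,1_{\mathcal K}\big((\lambda(x)+\lambda(y))|U|+\lambda(x)|(\psi,\nabla\psi)|\big),\qquad|B(U,\psi)|\le\delta_1|\mathbf u|.\tag{8}$$
*Then $\mathbf u=0$.*

*Proof.* Mollify $\pi$ at scale $2^{-n}$. This gives $\|\nabla\pi_n\|_\infty\lesssim n$ and $|\pi_n-\pi|\lesssim n2^{-n}$. Let $T_0<T_2<T_1<T$. Multiply $(U,\psi)$ by a nonincreasing time cutoff that equals $1$ for $t\le T_1$ and $0$ near $T$.

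Apply (7) with $\pi_n$, with $\gamma=\Lambda n$ and with the weight $e^{-\gamma(t-T_0)}$. This is justified by inserting a spatial cutoff whose radius tends to infinity.

Outside the strips $x<2^{-n}$ and $|y|<2^{-n}$ we have $\lambda(x)+\lambda(y)\lesssim n$. The strips contribute $O(n2^{-n/2})$. Also $\lambda\in L^2_{loc}$. So for a large fixed $\Lambda$ the remaining terms of (8) are absorbed, and
$$\|U\|_{L^2(t<T_2)}+\|\psi\|_{L^2(t<T_2)}\lesssim e^{\Lambda n(T_2-T_0)}n2^{-n/2}+e^{-\Lambda n(T_1-T_2)}.$$
The right side tends to $0$ if $\Lambda(T_2-T_0)\le1/4$. Since $\Lambda$ does not depend on $T_0$, we can repeat the argument up to $T$. ∎

**Uniqueness in Theorem 1.** Subtract the equations (4) for two solutions, with $\varepsilon$ small. By (E1), (E4) and (2), the difference satisfies (8) near the origin.

Use the new time $t'=t+x^2+y^2+|z|^2$. The difference is supported in $\{t\geq0\}$, so its support in $\{t'\le T\}$ lies in a small ball when $T$ is small. On that ball $J$ and $B$ change only slightly. Outside it we cut off $\pi-\bar\pi$.

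In the interior inequality $\psi$ is now evaluated at the earlier time $t'-x^2$. This is harmless, because the weight and the cutoff are nonincreasing. The proof of Lemma 4 shows that the difference vanishes for $t'\le T$. ∎

## 4. The iteration

### Parameters and norms

Set
$$M=m+2,\qquad \kappa=\frac1{32(d+3)},\qquad k'=\frac{4M}\kappa,\qquad k=k'+d+2 .$$
We shall choose $\Lambda$ large, then $\delta$ small, then $\eta\le\delta^2$ small. Implicit constants never depend on $n,\delta,\eta$. They depend on $\Lambda$ only in Step 4.

At level $n\ge1$ put $\nu=\nu_n=2^{-n}$, $\ell=1+\delta n$ and $\gamma=\Lambda\ell$. Let $\varphi=\tanh$ and $w=\varphi(x)^{-1/4}$. Now $Z^\alpha$ denotes a word of length $|\alpha|$ in the fields
$$\partial_t,\quad\partial_z,\quad Z_x=\varphi(x)\partial_x,\quad Z_y=\varphi(y)\partial_y,\quad\nu\partial_y .$$

All these fields are tangent to $x=0$. Their commutators with each other are smooth multiples of fields in the list. Their commutators with $\partial_x$ and $\partial_y$ are smooth multiples of $\partial_x$ and $\partial_y$ respectively. Define
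$$\|f\|_j=\sum_{|\alpha|\le j}\|Z^\alpha f\|_0,\qquad|f|_j=\sum_{|\alpha|\le j}|Z^\alpha f|_0,\qquad[f]=\max_{|\alpha|\le M}\|Z^\alpha f\|_{C^{3/4}(t\le3)} .$$
For functions that vanish when $t\le-3$, these norms do not increase with the level. All pointwise bounds below refer to $t\le3$.

**Lemma 5.** *The following hold uniformly in the level, for smooth functions.*

*(a) Let $\varrho=|\varphi(y)|+\nu$ and $|\alpha|<M$. Then $|\partial_xZ^\alpha f|\lesssim w[f]$ and $|\partial_yZ^\alpha f|\lesssim\varrho^{-1/4}[f]$. If $f=0$ on $y=0$, then $|Z^\alpha(f\,\partial_yf_1)|\lesssim[f][f_1]$.*

*(b) We have $\gamma\|f\|_{j-1}\lesssim\|f\|_j$. For compactly supported $f_i$ and $\sum|\alpha_i|\le j$,*
$$\Big\|\prod_iZ^{\alpha_i}f_i\Big\|_0\lesssim\sum_i\|f_i\|_j\prod_{l\ne i}\|f_l\|_\infty .$$
*The same inequalities hold on the boundary.*

*(c) If $f$ is odd in $y$ and supported in $|X|<3$, then $\|f/\varphi(y)\|_j\lesssim\|\partial_yf\|_j$. The same holds for sup norms of conormal derivatives at fixed $x$.*

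*Proof.* (a) The functions $Z_xZ^\alpha f$ and $Z_yZ^\alpha f$ are $C^{3/4}$ and vanish on $x=0$ and $y=0$ respectively. The function $\nu\partial_yZ^\alpha f$ is $C^{3/4}$ and has mean $O(\nu^{3/4}[f])$ over $0<y<\nu$. These facts give the first two bounds.

Now let $f=0$ on $y=0$. A word without $y$-fields preserves this vanishing. In any other word a $y$-field can be moved to the front. In both cases $|Z^\alpha f|\lesssim\varrho^{3/4}[f]$, and the product bound follows.

(b) Use the measure $e^{-2\gamma t}dX$. Integration by parts gives $\gamma\|f\|_{L^r}\lesssim\|\partial_tf\|_{L^r}$ for $r<\infty$. For $r_0\ge2$ and $2/r_0=1/r_1+1/r_2$ it also gives
$$\|Zf\|_{L^{r_0}}^2\lesssim\|f\|_{L^{r_1}}\big(\|Z^2f\|_{L^{r_2}}+\gamma\|Zf\|_{L^{r_2}}\big).$$
So the sequence $\max_{|\alpha|=i}\|Z^\alpha f\|_{L^{2j/i}}$ is log-convex in $i$, up to constants. Hölder's inequality finishes the proof.

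(c) Write $f/y=\int_0^1(\partial_yf)(\tau y)\,d\tau$, apply the fields, and use Minkowski's inequality. ∎

### The scheme

Let $h_n(X)=\int h(X+\nu X')\,\omega(X')\,dX'$. Here $\omega$ is a mollifier, even in $y$ and supported in $\{|X|<1,\ x>0\}$. Define $s_n$ from $s$ in the same way.

Integration by parts shows that $Z^\alpha h_n$ is a smooth combination of such averages of the $Z^\beta h$, $|\beta|\le|\alpha|$. These averages have other kernels and involve no field $\nu\partial_y$. Hence, for $|\alpha|\le k$,
$$\|Z^\alpha h_n\|_{C^{3/4}}\lesssim\eta,\qquad|\nabla Z^\alpha h_n|\lesssim\eta n,\qquad|h_n-h|\lesssim\eta n\nu,\qquad|Z^\alpha s_n|\lesssim1 .\tag{9}$$

For $|\alpha|<k$, the $v$-entry of $h_n$ satisfies $|\partial_yZ^\alpha\,\cdot\,|\lesssim\eta w$, by (5). The other entries that occur in $N^\sharp$ satisfy $|\partial_yZ^\alpha\,\cdot\,|\lesssim\eta$, because $\partial_y\partial'\psi^*=\partial'\psi^*_y$.

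Start from $\mathbf u_1=0$. Given $\mathbf u_n$, put $a_n=\theta\mathbf u_n+h_n$ and define $\mathbf u_{n+1}$ by
$$\mathcal E(a_n)U_{n+1}=F^\sharp(X,a_n,s_n),\qquad B(U_{n+1},\psi_{n+1})=N^\sharp(X,a_n).\tag{10}$$
Define
$$Y=\|\partial_xU\|_{k-1}+\|\partial_yE\|_{k-1},\qquad \mathsf e(\mathbf u)=\gamma^{1/2}\|U\|_k+|\mathbf u|_k+\Lambda^{1/4}\gamma^{-1/2}Y .$$

We prove the following by induction on $n$.

* **(I1)** $[\mathbf u_{j+1}-\mathbf u_j]\le\delta^3\nu_j^\kappa$ at level $j$, for all $j<n$.
* **(I2)** $|\nabla Z^\alpha\mathbf u_n|\le\delta n$ and $|\partial_xZ^\alpha U_n|+|\partial_yZ^\alpha E_n|\le\delta w$ at level $n$, for $|\alpha|\le m$.
* **(I3)** $\mathsf e(\mathbf u_n)\le n^2$ at level $n$.

Assume these hold up to $n$, and write $a=a_n$. For small $\delta$, (I1) gives $[\mathbf u_n]\le\delta^2$. Put $\tilde{\mathfrak v}=\mathfrak v/\varphi(y)$, so that $\mathfrak v\partial_y=\tilde{\mathfrak v}Z_y$. For $|\alpha|\le m$ we then have
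$$[a]\lesssim\delta,\qquad|\nabla Z^\alpha a|\lesssim\delta n,\qquad|\partial_yZ^\alpha\mathfrak v|+|Z^\alpha\tilde{\mathfrak v}|\lesssim\delta\min(n,w).\tag{11}$$

So Theorem A applies when $\Lambda$ is large. It gives a smooth solution $\mathbf u:=\mathbf u_{n+1}$, which has the right parity by uniqueness. Write the interior equation as $LU=f$. Define the finite numbers
$$P=\delta^2+[\mathbf u],\qquad Q=1+P/\delta .$$

### Step 1. Logarithmic gradient bounds

We claim that, for $|\alpha|\le m$,
$$|\nabla Z^\alpha\mathbf u|\lesssim Pn,\qquad|\partial_xZ^\alpha U|+|Z^\alpha\mathcal YU|\lesssim P\min(n,w).\tag{12}$$

*The weighted bound.* By Lemma 5(a) and (E2), for $|\alpha|<M$,
$$|Z^\alpha(\mathfrak v\partial_yU)|\lesssim P,\qquad|Z^\alpha(\partial_xE+A(a)\partial_yE)|\lesssim P.\tag{13}$$
Since $|\partial_xZ^\alpha U|\lesssim Pw$ and $A$ is invertible, $|Z^\alpha\mathcal YU|\lesssim Pw$ for $|\alpha|<M$.

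*The boundary values.* We have
$$|\partial_yZ^\alpha(p,V)|\lesssim P\quad\text{on }x=0,\qquad|\alpha|\le m.\tag{14}$$
To see this, differentiate the $p$- and $V$-rows of the boundary condition and use (E4).

* The linear part involves only $\partial_y\partial'\psi=\partial'\psi_y$, which contributes $O(P)$.
* In $\partial_yN^\sharp$, the coefficient of $\partial_y\mathfrak v$ vanishes on $y=0$ by parity and has $[\,\cdot\,]\lesssim\delta$. By Lemma 5(a) this term contributes $O(\delta^2)$.
* The other terms contribute $O(\delta^2+\eta)$.

*The elliptic part.* Let $\Delta_j$, $j\ge0$, be Littlewood–Paley projections to $y$-frequencies of size $2^j$. If $W=(W_p,W_v)$ is smooth and bounded with such frequencies, then
$$2^j\|W\|_\infty\lesssim\|(\partial_x+A_0\partial_y)W\|_\infty+2^j\|W_p|_{x=0}\|_\infty.\tag{15}$$

Indeed, $i\xi A_0$ has eigenvalues $\pm|\xi|/\mu$. Its eigenvectors depend only on $\operatorname{sgn}\xi$ and have nonzero $p$-components. Integrate the growing mode from $x=\infty$. Integrate the decaying mode from $x=0$, where it is determined by $W_p$ and the growing mode. At these frequencies $e^{-x|D_y|/\mu}$ has norm $O(e^{-2^jx/C})$ on $L^\infty$, and (15) follows.

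Put $E_\alpha=Z^\alpha E$ for $|\alpha|\le m$. Use (13), and eliminate the lower-order $x$-derivatives recursively. This gives
$$\partial_xE_\alpha+A(a)\partial_yE_\alpha=\sum_{|\beta|<|\alpha|}C_\beta\,\partial_yE_\beta+O(P),$$
with $C_\beta$ bounded in $C^{3/4}$.

For any $C$ bounded in $C^{3/4}$, the bound $|\partial_yE_\beta|\lesssim P|\varphi(y)|^{-1/4}$ yields
$$|[\Delta_j,C]\partial_yE_\beta|\lesssim P\int\frac{2^j|y-y'|^{3/4}}{(1+2^j|y-y'|)^{4}}\,|\varphi(y')|^{-1/4}dy'\lesssim P .$$
Apply (15) to $\Delta_jE_\alpha$, use (14), and induct on $|\alpha|$. We obtain
$$\|\Delta_j\partial_yE_\alpha\|_\infty\lesssim P+\delta\|\Delta_j\partial_yE_\alpha\|_\infty ,$$
and hence $\|\Delta_j\partial_yE_\alpha\|_\infty\lesssim P$.

Sum this over $0\le j\le2n$. Lower frequencies contribute $O(P)$. Higher frequencies contribute at most $C\nu^2\|\partial_y^2E_\alpha\|_\infty\lesssim P$, because $\nu\partial_y$ is one of our fields. Thus $|\partial_yE_\alpha|\lesssim Pn$.

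The equation now gives $|\partial_xZ^\alpha U|\lesssim Pn$. The last row of the boundary condition gives $|\partial_yZ^\alpha\psi_y|\lesssim Pn$. Only $\partial_yV$ remains to be estimated.

*The transported part.* Put $\Omega=\partial_yV+b(a)\partial_yp$. Differentiate the rows in (E3), whose right side we call $f_V$. The terms $\partial_x\partial_yp$ cancel:
$$\begin{aligned}\mathfrak D\Omega+c_0(\partial_y\mathfrak v)\Omega={}&\partial_yf_V-(\partial_yb)\partial_xp-\partial_y(b'\cdot\partial'p)-(\partial_yc')\cdot\partial'V-(\partial_yc_0)\,\mathfrak v\partial_yV\\&+\big(c_0b\,\partial_y\mathfrak v+\mathfrak Db\big)\partial_yp+b\,(c'\cdot\partial'+c_0\tilde{\mathfrak v}Z_y)\partial_yp .\end{aligned}$$
The function $f_V$ does not contain $s_n$. So by (9), (11), (13) and the weighted bound, every conormal derivative of order at most $m$ of the right side is $O(Pnw^2)$.

Commute with $Z^\alpha$, and eliminate $x$-derivatives by means of the equation. Using (11) again,
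$$|\mathfrak DZ^\alpha\Omega|\lesssim w^2\Big(Pn+\sum_{|\beta|\le m}|Z^\beta\Omega|\Big),\qquad|\alpha|\le m .$$

Each backward integral curve of $\mathfrak D$ reaches either $x=0$, where (14) holds, or $t=-3$, where $\Omega=0$. The function $\sigma=t+\min(x,1)^{1/2}$ is bounded for $|t|\le3$, and $\mathfrak D\sigma\gtrsim w^2$.

Integrate along the curves. For a large fixed $C_1$, the quantity $\max_\beta\sup e^{-C_1\sigma}|Z^\beta\Omega|$ appears on the right with a factor $O(1/C_1)$ and is absorbed. Hence $|Z^\alpha\Omega|\lesssim Pn$, which proves (12).

### Step 2. The conormal energy

Put $R=\ell\|U\|_k+|\mathbf u|_k$. Let $R^-,Y^-,\mathsf e^-$ be the corresponding quantities for $\mathbf u_n$, and put $\mathsf S=R^-+\eta n^2$. By (9) and Lemma 5,
$$\|a\|_k+\ell\|a\|_{k-1}+\ell\|\mathfrak v\|_k+\|f\|_k\lesssim\mathsf S,\qquad\|\nabla_{x,y}\mathfrak v\|_{k-1}+\|\tilde{\mathfrak v}\|_{k-1}\lesssim Y^-+\mathsf S .$$

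We shall use $P\le Q\delta$ and $Pn\le Q\ell$ repeatedly. The function $a$ is supported in $|X|\le5/2$. So in applying Lemma 5(b) we may cut off $U$ inside $|X|<3$, where (12) holds. In particular,
$$\|\tilde{\mathfrak v}Z_yU\|_{k-1}\lesssim\delta n\|U\|_k+P\|\tilde{\mathfrak v}\|_{k-1}\lesssim R+Q(\delta Y^-+\mathsf S).\tag{16}$$
Consequently $\|\mathcal YU\|_{k-1}\lesssim\|\partial_yE\|_{k-1}+R+Q(\delta Y^-+\mathsf S)$.

*Normal derivatives.* By (E2), (16) and Lemma 5(b),
$$\|(\partial_x+A_0\partial_y)E\|_{k-1}\lesssim\delta Y+R+Q(\delta Y^-+\mathsf S).$$
Extend the boundary value of $p$ to $x>0$ by $p^\flat=e^{-x}(H_0(\partial'\psi,0))_p+N^\sharp_p(X,a)$. By (E4) and $\partial_y\partial'\psi=\partial'\psi_y$,
$$\|\nabla_{x,y}p^\flat\|_{k-1}\lesssim R+\delta Y^-+\mathsf S .$$

If $W_p=0$ on $x=0$, then $\|\nabla_{x,y}W\|_0\lesssim\|(\partial_x+A_0\partial_y)W\|_0$. To see this, expand a suitably weighted sum of the squares of the two rows. The cross term is a Jacobian and integrates to zero.

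Apply this to $W=Z^\alpha(p-p^\flat,v)$, inductively for $|\alpha|\le k-1$. Then use $\partial_xU=f-K(a)\mathcal YU$ and absorb $\delta Y$. The result is
$$Y\lesssim R+Q(\delta Y^-+\mathsf S).\tag{17}$$

*Commutators.* We claim that, for $|\alpha|\le k$,
$$\|LZ^\alpha U\|_0\lesssim Y+R+Q(Y^-+\mathsf S).\tag{18}$$
The terms $[Z^\alpha,\partial_x]U$ and $[Z^\alpha,\partial_y]E$ are $O(Y)$. Two commutators remain.

The first is $[Z^\alpha,K(a)]\mathcal YU$. Consider its term $K'(a)(Z^\alpha a)\mathcal YU$. On the parts of $a$ that come from $U_n$ and $h_n$, use $|\mathcal YU|\lesssim Pn$. On the part that comes from $(\psi_n,\nabla\psi_n)$, use $|\mathcal YU|\lesssim Pw$ and $w\in L^2_{loc}(dx)$. Both contributions are $O(Q\mathsf S)$.

Every other term has at least two differentiated factors. Lemma 5(b) with $j=k-2$ bounds it by $Pn\|a\|_{k-1}+\|\mathcal YU\|_{k-1}$, which is admissible in (18).

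The second commutator is $[Z^\alpha,\tilde{\mathfrak v}Z_y]U$. Since $|Z^\beta\varphi(y)|\lesssim\varrho$, its extreme term is
$$(Z^\alpha\tilde{\mathfrak v})Z_yU=(Z^\alpha\mathfrak v)\,\partial_yU+O\Big(\sum_{|\beta|<k}|Z^\beta\tilde{\mathfrak v}|\ \varrho|\partial_yU|\Big).$$
This has norm $\lesssim Pn\|\mathfrak v\|_k+P\|\tilde{\mathfrak v}\|_{k-1}$.

The term $\tilde{\mathfrak v}[Z^\alpha,Z_y]U$ is $O(\delta n\|U\|_k)$. To the remaining terms apply Lemma 5(b) with the factors $Z\tilde{\mathfrak v}$ and $Z^2U$ and with $j=k-2$. This gives $\delta n\|U\|_k+P\|\tilde{\mathfrak v}\|_{k-1}$, and (18) follows.

*Conclusion.* Words that contain $Z_x$ have zero boundary data. For the other words, (E4) and Lemma 5(b) give
$$|B(Z^\alpha U,Z^\alpha\psi)|_0\lesssim\delta|\mathbf u_n|_k+\eta+\gamma^{-1}|\mathbf u|_k .$$
Apply (7) to each $(Z^\alpha U,Z^\alpha\psi)$, and add $\Lambda^{1/4}\gamma^{-1/2}$ times (17). Since $\gamma^{-1/2}R\le\Lambda^{-1/2}\mathsf e$ and $\gamma^{-1/2}Y\le\Lambda^{-1/4}\mathsf e$, we get
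$$\mathsf e\lesssim\Lambda^{-1/4}\mathsf e+Q\big((\delta+\Lambda^{-1/4})\mathsf e^-+\eta n^2\big).$$
For $\Lambda$ large and $\delta$ small, (I3) now gives
$$\mathsf e(\mathbf u)\le Qn^2/4.\tag{19}$$

### Step 3. Differences

Let $\dot{\mathbf u}_n=\mathbf u_{n+1}-\mathbf u_n$, and let $d_n=\gamma^{1/2}\|\dot U_n\|_0+|\dot{\mathbf u}_n|_0$ at level $n$. By (7), $d_1\lesssim\eta$.

For $n\ge2$, subtract consecutive equations (10). By (E1), (E4) and (I2),
$$\begin{aligned}|\mathcal E(a_n)\dot U_n|&\lesssim\delta n|\dot U_{n-1}|+\delta w|\theta|\,|(\dot\psi_{n-1},\nabla\dot\psi_{n-1})|+n|h_n-h_{n-1}|+\eta|\chi|\,|s_n-s_{n-1}|,\\|B(\dot U_n,\dot\psi_n)|&\lesssim\delta|\dot{\mathbf u}_{n-1}|+|h_n-h_{n-1}| .\end{aligned}$$
The function $s_n-s_{n-1}$ is bounded and supported in $|y|\le2\nu$. So (7) and (9) give
$$d_n\le C(\Lambda^{-1}+\delta)\,d_{n-1}+C\eta\nu^{1/2}.$$
We may assume that the first coefficient is at most $1/2$. Then
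$$d_n\lesssim\eta\nu^{1/2}.\tag{20}$$

### Step 4. Closing the induction

Fix $\Lambda$, and take $\delta$ so small that $e^{6\Lambda\delta}\le2^{1/8}$. Then $e^{6\gamma}\lesssim\nu^{-1/8}$. So removing the weight on $t\le3$ costs at most a factor $\nu^{-1/8}$.

By (20), $\dot{\mathbf u}_n$ has unweighted $L^2$ norm $O(\eta\nu^{3/8})$; the $\psi$-entries are measured on the boundary. By (12) and (I2), its $W^{1,\infty}$ norm is $O(Qn)$. The inequality $\|f\|_\infty\lesssim\|f\|_{L^2}^{\vartheta}\|f\|_{W^{1,\infty}}^{1-\vartheta}$, with $\vartheta=2/(d+3)=64\kappa$, gives
$$\|\dot{\mathbf u}_n\|_\infty\lesssim Q(\eta\nu)^{16\kappa}.\tag{21}$$

A sup norm is controlled by the $L^2$ norms of the derivatives of order at most one in each variable. The single $x$-derivative is controlled by $Y$, and $\partial_y=\nu^{-1}(\nu\partial_y)$. Hence (19) gives
$$\|Z^\alpha\mathbf u\|_\infty\lesssim Q\nu^{-2},\qquad\|Z^\alpha\partial_y\mathbf u\|_\infty\lesssim Q\nu^{-3},\qquad|\alpha|\le k'.\tag{22}$$

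Each field satisfies Landau's inequality $\|Zf\|_\infty^2\le4\|f\|_\infty\|Z^2f\|_\infty$ on $t\le3$. So we may interpolate sup norms between word lengths $0$ and $k'$. Since $M/k'=\kappa/4$, the bounds (12) and (22) give
$$\|\nabla Z^\alpha\mathbf u\|_\infty\lesssim Q\nu^{-\kappa},\qquad|\alpha|\le M.\tag{23}$$
Here the $x$-derivative is recovered from the equation.

The bounds (22) and (23) also hold for $\mathbf u_n$, by the previous stage, at which $Q\le2$. Interpolating (21) with (22) therefore gives $\|Z^\alpha\dot{\mathbf u}_n\|_\infty\lesssim Q(\eta\nu)^{8\kappa}\nu^{-\kappa}$ for $|\alpha|\le M$.

Finally, $\|f\|_{C^{3/4}}\lesssim\|f\|_\infty^{1/4}\|f\|_{W^{1,\infty}}^{3/4}$ and (23) yield
$$[\dot{\mathbf u}_n]\le CQ(\eta\nu)^\kappa.\tag{24}$$

Choose $\eta$ so that $C\eta^\kappa\le\delta^3/2$. Then $P\le2\delta^2+\frac12\delta^3(1+P/\delta)$, so $P\le3\delta^2$ and $Q\le2$. The three hypotheses follow for $n+1$:

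* (24) gives (I1).
* (12) gives (I2), because $C\delta^2\le\delta$.
* (19) gives (I3), because raising the level multiplies $\mathsf e$ by at most $\sqrt2$.

This completes the induction.

## 5. End of the proof of Theorem 1

By (I1), the iterates converge on $t\le3$ to some $\mathbf u$. For words without $\nu\partial_y$ and $|\alpha|\le M$, we have $|Z^\alpha(\mathbf u-\mathbf u_n)|\lesssim2^{-\kappa n}$. In particular the first derivatives converge locally uniformly where $x>0$ and $y\ne0$. So $\mathbf u$ solves (6). By parity, $v=0$ on $y=0$.

For $|\alpha|\le m$ and every $n$, (I2) gives
$$|Z^\alpha\mathbf u(X)-Z^\alpha\mathbf u(X')|\lesssim n|X-X'|+2^{-\kappa n}.$$
Choosing $2^{-\kappa n}\approx|X-X'|$ shows that $Z^\alpha\mathbf u$ is LL. Thus $\mathbf u$ is locally of class $\mathcal L^m$. By (20) it is also in $L^2$ on $t\le3$.

For $t\le0$, both $\mathbf u$ and $\mathbf u^\chi$ solve (6). By (E1) and (E4) their difference satisfies (8), so it vanishes by Lemma 4. Near the origin $\mathbf u^\chi=\mathbf u^*$, and (6) coincides with (4). Restricting to $y\ge0$ and undoing the scaling gives the required extension. ∎

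**Cauchy data.** Theorem 1 also applies to $C^\infty$ data that are compatible to infinite order. By this we mean the values at $t=0$ of a $C^\infty$ pair with $v=\psi_y=0$ on $y=0$ that solves the other equations up to errors flat at $t=0$.

Extend these errors by zero to $t>0$ and add them to the right sides. After reflection they are smooth functions of $(X,|y|)$, with a factor $s$ in the $v$-equation only. The error in the $\psi_y$-condition vanishes on the wall, so it is $y$ times such a function. Hence (E1)–(E4) still hold and the proof is unchanged.

## 6. Proof of Theorem 2

We work in the unscaled variables at $t=z=0$, and we omit the superscript $+$.

In $\mathcal L^1$ we have $|\partial_xU|\lesssim\lambda(x)$, $|\partial_yU|+|\psi_{yy}|\lesssim\lambda(y)$ and $|v|+|\psi_y|\lesssim y\lambda(y)$. So $v\partial_yU=O(y^{1/2})$. By (E1) and (E2), both $\partial_xU$ and $\partial_yE$ are $O(\min(\lambda(x),\lambda(y)))=O(\lambda(r))$.

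The function $\partial'U$ is LL, and $\partial'v=0$ on the wall. Freeze the coefficients of (1) at the origin and eliminate $\partial_xu_1$. For some constant $C_0$,
$$\rho q\,\partial_xv+\partial_yp=\rho\,\mathrm{II}(u,u)+O(r^{1/2}),\qquad\rho q\,\partial_yv-\mu^2\partial_xp=C_0+O(r^{1/2}).\tag{25}$$

On the shock $p=\mathcal P(p^-,S^-,q^-)$, where
$$q^-=\frac{\xi_i(u^-)^i-v^-\psi_y-\psi_t}{(G^{ij}\xi_i\xi_j+\psi_y^2)^{1/2}},\qquad\xi=(1,-\psi_z).$$
Differentiate in $y$. The terms $\partial'\psi_y$, $\psi_y\psi_{yy}$ and $v^-\psi_{yy}$ are $O(y^{1/2})$. On the wall, (1) gives $\tilde\partial_yp^-=\rho^-\mathrm{II}(u^-,u^-)$. By the definition (3), therefore,
$$p(0,y)=p(0)+(\rho\,\mathrm{II}(u,u)-\mathfrak m)\,y+p_1(y),\qquad p_1(0)=0,\quad p_1'=O(y^{1/2}).$$

Put $\zeta=x/\mu+iy$ and
$$\Psi=p-p(0)-\rho\,\mathrm{II}(u,u)\,y+\frac{C_0x}{\mu^2}-p_1(y)+\frac{i\rho q}{\mu}\,v-\frac{2\mathfrak m}\pi\,\zeta\log\zeta .$$
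Then $\Psi$ is real on $y=0$ and purely imaginary on $x=0$. By (25), $\bar\partial\Psi=O(|\zeta|^{1/2})$. Schwarz reflection in both axes extends $\Psi$ continuously to a disc, with the same bound on $\bar\partial\Psi$.

Up to a holomorphic function, $\Psi$ is the Cauchy transform of $\bar\partial\Psi$. Since $\Psi(0)=0$,
$$|\Psi(\zeta)|\lesssim|\zeta|+|\zeta|\int_{|\zeta'|<1}\frac{|\zeta'|^{1/2}}{|\zeta'|\,|\zeta'-\zeta|}\,dA(\zeta')\lesssim|\zeta| .$$

The real part is the stated formula for $p$. The imaginary part gives
$$v=\frac{2\mathfrak m\mu}{\pi\rho q}\,y\log r+O(r).$$
On the shock, the jump conditions give $v=(q^--q^+)\psi_y+O(y)$. The formula for $\psi_y$ follows. ∎

## 7. Proof of Corollary 3

**Existence.** For $t\le0$ the plane shock is a shock solution that belongs to every class $\mathcal L^k$. Theorem 1 extends it near each point of the compact edge at $t=0$. Near every other point of $\{t=0\}$, the continued plane shock is itself a solution.

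These local solutions agree near every point of $\{t=0\}$ where two of them are defined. At edge points this is the uniqueness statement in Theorem 1. At other points we compare with the plane shock and repeat the uniqueness argument of Section 3. At interior points of the front no reflection is needed. At points behind the front we write both solutions in the coordinates of the plane shock, and no boundary terms occur.

Take a finite cover of the edge and shrink it slightly. By compactness the solutions agree on all overlaps up to some time $T>0$, so they glue together. The entropy condition persists by continuity.

**The singularity.** Ahead of the shock the gas is uniform and at rest. So $u^+=(q^+-q^-)\mathbf e$ at the foot, and (3) becomes
$$\mathfrak m=\big(\rho^+(q^--q^+)^2-q^-\mathcal P_q\big)\,\mathrm{II}(\mathbf e,\mathbf e).$$
For an ideal gas, with $\mathsf M=q^-/c^-$ now the local Mach number,
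$$\mathcal P=\frac{2\rho^-(q^-)^2-(\Gamma-1)p^-}{\Gamma+1},\qquad\frac{\rho^+}{\rho^-}=\frac{q^-}{q^+}=\frac{(\Gamma+1)\mathsf M^2}{(\Gamma-1)\mathsf M^2+2}.$$
Substituting,
$$\mathfrak m=\frac{4\rho^-(q^-)^2}{\Gamma+1}\cdot\frac{(2-\Gamma)\mathsf M^4-4\mathsf M^2+1}{\mathsf M^2\big((\Gamma-1)\mathsf M^2+2\big)}\ \mathrm{II}(\mathbf e,\mathbf e).$$
For small $T$ the local Mach number stays close to its initial value. Theorem 2 completes the proof. ∎

For $\Gamma=1.4$ the exceptional Mach number is about $2.531$.

As a check on (3), take a steady plane flow that is irrotational and isentropic upstream. Then (3) gives
$$\mathfrak m=\frac{2\rho^-(q^-)^2}{\Gamma+1}\,(\Gamma+1+\mathsf M^{-2}-\mathsf M^2)\,\mathrm{II}(\mathbf e,\mathbf e).$$
For $\Gamma=1.4$ this vanishes at $\mathsf M\approx1.662$, the exceptional value of the classical steady theory.
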